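\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathbf P}
\newcommand{\IP}{\{\mathbf I-\mathbf P\}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\bf Rough Fields and the Two-species Vlasov-Maxwell-Landau System in the Whole Space: the Threshold $H^{3/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global solutions near a Maxwellian to the two-species Vlasov-Maxwell-Landau system in $\R^3$, for very soft and Coulomb potentials. The perturbation of the distribution function is assumed small in a polynomially weighted $L^2\cap L^\infty$ space, and the electromagnetic field small in $H^s$ for some $s>3/4$. No derivative of the distribution function and no negative Sobolev or $L^1$ norm is used, and the field may be unbounded. If the data are also smooth, with derivatives of any size, the solution is smooth and unique. The exponent $3/4$ cannot be lowered: for every $s<3/4$, fields that are arbitrarily small in $H^s$ drive the plasma a fixed distance away from the Maxwellian in an arbitrarily short time.
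\end{abstract}

\section{Introduction and main results}

Consider ions $(+)$ and electrons $(-)$ that interact through their own electromagnetic field and through grazing collisions. With all physical constants normalized, their densities $F_\pm(t,x,v)$, $x,v\in\R^3$, obey the Vlasov-Maxwell-Landau (VML) system
\begin{equation}\label{VML}
\begin{cases}
\partial_tF_\pm+v\cdot\nabla_xF_\pm\pm(E+v\times B)\cdot\nabla_vF_\pm=Q(F_++F_-,F_\pm),\\
\partial_tE-\nabla_x\times B=-j,\quad \partial_tB+\nabla_x\times E=0,\quad \nabla_x\cdot E=\rho,\quad\nabla_x\cdot B=0,
\end{cases}
\end{equation}
where $J=(\rho,j)=\int(1,v)(F_+-F_-)dv$. The Landau operator is
\[
Q(u,f)=\nabla_v\cdot(a[u]\nabla_vf-b[u]f)=a[u]:\nabla_v^2f-c[u]f,
\]
with $a[u]=\Phi*u$, $b[u]=\nabla_v\cdot a[u]$, $c[u]=\nabla_v\cdot b[u]$ and $\Phi(v)=|v|^{\gamma}(|v|^2I-v\otimes v)$. Throughout, $-3\le\gamma<-2$. The Coulomb case is $\gamma=-3$.

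Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F_\pm=\mu+g_\pm$. We write
\[
g=[g_+,g_-],\quad u=g_++g_-,\quad q_1=[1,-1],\quad Z=(E,B),\quad K=E+v\times B,\quad \T=\partial_t+v\cdot\nabla_x .
\]
The kinetic equation becomes
\begin{equation}\label{g}
\T g=\mathcal Lg+q_1E\cdot v\mu+\mathbf N,\qquad \mathcal L_\pm g=2Q(\mu,g_\pm)+Q(u,\mu),\qquad \mathbf N_\pm=Q(u,g_\pm)\mp K\cdot\nabla_vg_\pm .
\end{equation}
The data $g_0$, $Z_0=(E_0,B_0)$ are always assumed to satisfy $\nabla_x\cdot E_0=\rho_0$ and $\nabla_x\cdot B_0=0$. The null space of $\mathcal L$ is spanned by $[1,0]\mu$, $[0,1]\mu$, $[1,1]v_i\mu$ and $[1,1]|v|^2\mu$. We denote by $\PP g$ the element of this space that has the same two masses, total momentum and total energy as $g$.

We use the following notation. The $L^p$ norms of $\jv^mf$ over $\R^3_v$, $\R^6_{x,v}$ and $[0,T]\times\R^6$ are $|f|_{p,m}$, $\|f\|_{p,m}$ and $\tn f_{p,m}$. A single index denotes the weight, with $p=2$, and no index means the plain $L^2$ norm. The corresponding spaces on $\R^6$ are $L^p_m$, and $H^N_m$ is the Sobolev space on $\R^6$ with weight $\jv^m$. We put $\|f\|_{\mathcal H_m}=\|(f,\nabla_vf,\nabla_v^2f)\|_m$ and $L^p(Y)=L^p(0,T;Y)$. With $I_n=[n,n+1]\cap[0,T]$, the norm of $\ell^p(Y)$ is the $\ell^p$ norm of the sequence $\|f\|_{L^2(I_n;Y)}$. The letter $\kappa$ stands for small positive constants.

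A \emph{solution} on $[0,T]$ is a distributional solution with $g\in L^\infty(L^2_8\cap L^\infty_8)$, $\nabla_vg\in L^2(L^2_8)$ and $Z\in L^\infty(L^2)$. It is \emph{regular} if $g\in C([0,T];H^N_m)$ and $Z\in C([0,T];H^N)$ for all $N,m$. Regular data are defined in the same way. The constant $\eps_*>0$ below depends only on $\gamma$.

\begin{theorem}\label{T1}
Let $\frac34<s<\frac56$ and $m\ge8$. There are $k\ge m$ and $\eps_0>0$ such that, if
\[
Y_0=\|g_0\|_k+\|g_0\|_{\infty,k}+\|(E_0,B_0)\|_{H^s}\le\eps_0,
\]
then the following holds.
\begin{itemize}
\item[(1)] The system \eqref{VML} has a global solution with
\[
\sup_{t\ge0}\big(\|g\|_k+\|g\|_{\infty,m}+\|(E,B)\|_{H^s}\big)^2+\int_0^\infty\big(\|E\|_{H^{s-1/2}}^2+\|\nabla_xB\|^2_{H^{s-3/2}}\big)dt\lesssim Y_0^2,
\]
and $\|g(t)\|_{\infty,m}\to0$ as $t\to\infty$. If $F_\pm\ge0$ initially, then $F_\pm\ge0$ for all times.
\item[(2)] Suppose in addition that $(E_0,B_0)\in H^N$ and $g_0\in H^N_l$ for some $N\ge5$ and all $l$, with norms of any size. Then the solution is bounded in these spaces on every finite time interval. It is the only solution with $\sup_t\|g\|_{\infty,8}\le\eps_*$.
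\end{itemize}
\end{theorem}

Our second result shows that the regularity index of the field is optimal.

\begin{theorem}\label{T2}
There are $\eps_2>0$, times $T_n\to0$ and divergence free Schwartz fields $(E_0^n,B_0^n)$ with the following properties. The fields tend to $0$ in $H^s$ for every $s<\frac34$. No solution on $[0,T_n]$ with data $F_{0,\pm}=\mu$, $(E_0^n,B_0^n)$ satisfies $\sup_{t\le T_n}\|g\|_{\infty,8}\le\eps_2$.
\end{theorem}

\begin{remark}\rm Some comments are in order.
\begin{itemize}
\item The bound $s<\frac56$ does not restrict the data, since $H^s$ decreases as $s$ grows.
\item Lei and Zhao \cite{LZ} require smallness of at least six derivatives of $\mu^{-1/2}g_0$ and of the field, together with smallness of a negative Sobolev norm. By Sobolev embedding, their data satisfy all the hypotheses of Theorem \ref{T1}, including those of (2).
\item We do not decide the endpoint $s=\frac34$, and we do not prove uniqueness for data that satisfy only $Y_0\le\eps_0$. We obtain no decay rate and no Gaussian bound. The weight $k$ is large and depends on $s$.
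\end{itemize}
\end{remark}

Let us recall the earlier work. Global solutions of \eqref{VML} with Coulomb potential are due to Duan \cite{Duan}, for data with fourteen small derivatives, Gaussian tails and a small $L^1_x$ norm. Lei and Zhao \cite{LZ} lowered the number of derivatives to six or seven and replaced $L^1$ by a negative Sobolev space. Wang \cite{Wang} gave another construction, in which a cancellation between the species speeds up the decay of $E$. On the torus, Cao, Deng and Li \cite{CDL} allow polynomial tails and need six small derivatives. In all these results the field is at least Lipschitz. Less regularity is needed when there is no magnetic field. Guo \cite{Guo12} treats the Vlasov-Poisson-Landau system with two small derivatives and large higher norms. For the Landau equation alone, Carrapatoso and Mischler \cite{CM} work in polynomially weighted $H^2_xL^2_v$, and Kim, Guo and Hwang \cite{KGH} work in $L^\infty$.

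The main ideas of the proofs are as follows.
\begin{itemize}
\item An unbounded Lorentz force is not a perturbation of the Landau operator. We use only that $Z$ multiplies $H^\theta_x$ into $L^2_x$, with a norm that is square integrable in time, for some $\theta<\frac14$. Lemma \ref{key} shows that subsolutions gain $\frac14$ of a derivative under such a force. Its dependence on $|v|$ is exactly what is needed to control velocity moments in the Coulomb case. Its proof adapts H\"ormander's commutator argument \cite{Ho}. The same lemma drives a De Giorgi iteration, in the spirit of \cite{GIMV,KGH}.
\item The multiplier bound comes from the improved Strichartz estimate of Klainerman and Tataru \cite{KT}. It requires $s>\frac34$. For another use of Strichartz estimates in the Vlasov-Maxwell setting see \cite{LS}.
\item Waves of frequency $\lambda$ are damped at the rate $\lambda^{-1}$, and not only at the rate $\lambda^{-2}$ given by the usual energy functionals. This rate was found by Li, Yang and Zhong \cite{LYZ} for hard spheres, by spectral analysis. We obtain it for the Landau operator from a functional concentrated on resonant velocities. It makes the Strichartz bound global in time.
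\item The current gains $\frac56$ of a derivative, of which $\frac23$ comes from hypoellipticity and $\frac16$ from velocity averaging \cite{GLPS}. Since $\frac56>\frac34$, no regularity of $g_0$ is needed. Polynomial tails are handled by the splitting method of \cite{GMM,CM}.
\item For Theorem \ref{T2} we build a wave that traps and accelerates a bunch of particles before collisions can release them. This is the phase stability principle of particle accelerators \cite{McM}. The bunch moves faster than light, which the non-relativistic model permits.
\end{itemize}

Section 2 contains the tools, Section 3 the a priori estimates, and Section 4 the proofs of the theorems.

\section{Preliminary}

Let $\sigma=a[\mu]$ and $A=a[2\mu+u]$. By \cite{Guo02},
\[
\sigma\zeta\cdot\zeta\sim\jv^\gamma(|\zeta|^2+|v\times\zeta|^2),\qquad|\nabla_v\sigma|\lesssim\jv^{\gamma+1}.
\]
We set $|f|_{\sigma,m}^2=\int\jv^{2m}(\sigma\nabla_vf\cdot\nabla_vf+\jv^\gamma f^2)dv$, which controls $|(f,\nabla_vf)|^2_{m-3/2}$. We write $\|f\|_{\sigma,m}$ for its $L^2_x$ norm.

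Let $\langle\cdot,\cdot\rangle_\mu$ and $|\cdot|_\mu$ be the inner product and norm of $L^2(\mu^{-1}dv)$. For $f=\mu^{-1/2}g$ put $|g|_*^2=\int(\sigma\nabla_vf\cdot\nabla_v\bar f+\jv^{\gamma+2}|f|^2)dv$. The standard coercivity estimates \cite{Guo02,Guo12} give, for $l\ge0$,
\begin{equation}\label{coer}
-\re\langle\mathcal Lg,g\rangle_\mu\gtrsim|\IP g|_*^2,\qquad -\re\langle\mathcal Lg,\jv^{2l}g\rangle_\mu\ge\kappa|\jv^{l-1/2}g|_\mu^2-C|g|_*^2 .
\end{equation}
The Gagliardo-Nirenberg inequality on unit balls in $v$ gives
\begin{equation}\label{GN}
|\nabla_vf|_{r,m}^2\lesssim|f|_{r_1,m_1}|(f,\nabla_v^2f)|_{r_2,m_2},\qquad \tfrac2r=\tfrac1{r_1}+\tfrac1{r_2},\quad 2m=m_1+m_2 .
\end{equation}

\begin{lemma}\label{coef}
(i) For $2\le p<\infty$ we have $|(a[u],b[u],c[u])|_{p,-2}\lesssim|u|_{p,3}$. Moreover $|Q(u,f)|_m\lesssim|u|_3|(f,\nabla^2_vf)|_m$.

(ii) If $|u|\le\eps\jv^{-8}$, then $|a[u]\zeta\cdot\zeta|\lesssim\eps\,\sigma\zeta\cdot\zeta$, $|b[u]|\lesssim\eps\jv^{\gamma+1}$ and $|c[u]|\lesssim\eps\jv^\gamma$.

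(iii) If $m\ge2$ and $|u|_{\infty,8}$ is small in terms of $m$, then for some $R_m$
\begin{equation}\label{wcoer}
\int\jv^{2m}fQ(2\mu+u,f)dv\le-\kappa|f|^2_{\sigma,m}+C_m\int_{|v|\le R_m}f^2dv .
\end{equation}

(iv) Let $\|u\|_{\infty,8}\le2\eps_*$ and $\T f\pm K\cdot\nabla_vf=Q(2\mu+u,f)+\nabla_v\cdot G+S$. Then for every $m\ge0$
\begin{equation}\label{en}
\frac d{dt}\|f\|_m^2+\kappa\|f\|_{\sigma,m}^2\lesssim\|f\|_m^2+\|G\|^2_{m+3/2}+\|S\|_m^2+\iint|E|\jv^{2m-1}f^2dxdv .
\end{equation}
\end{lemma}
\begin{proof}
Each of the three kernels is the sum of a finite measure and a bounded function. Also $\Phi\in L^2+L^\infty$ and $H^2_v\subset L^\infty_v$. This gives (i).

For (ii), note that $\Phi(v-v_*)\zeta\cdot\zeta\lesssim\jv^\gamma(|v\times\zeta|^2+|v_*|^2|\zeta|^2)$ when $|v-v_*|\ge\jv/4$. The remaining $v_*$ contribute $O(\eps\jv^{\gamma-3}|\zeta|^2)$. The same splitting bounds $b$ and $c$.

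For a weight $w(v)$, and with $b,c$ evaluated at $2\mu+u$, integration by parts gives
\begin{equation}\label{id}
\int w^2fQ(2\mu+u,f)=-\int w^2A\nabla_vf\cdot\nabla_vf+\frac12\int\big(A:\nabla_v^2w^2+2b\cdot\nabla_vw^2-cw^2\big)f^2 .
\end{equation}
As $|v|\to\infty$, we have $\operatorname{tr}\sigma=(2+o(1))|v|^{\gamma+2}$, $b[\mu]\cdot v=(-2+o(1))|v|^{\gamma+2}$ and $c[\mu]=(-2(\gamma+3)+o(1))|v|^\gamma$. So for $w=\jv^m$ the bracket equals
\[
\big(4(\gamma+3-2m)+o(1)+O_m(|u|_{\infty,8})\big)\jv^{\gamma}w^2 .
\]
This proves (iii). It also proves (iv), because $A\ge\sigma$ for small $\eps_*$ and $(v\times B)\cdot\nabla_vw=0$.
\end{proof}

We use the maximal regularity of the Kolmogorov operator, see \cite{DY}. If $1<p<\infty$ and $f(0)=0$, then, uniformly in $T$,
\begin{equation}\label{Kol}
\tn{(\nabla_v^2f,|D_x|^{2/3}f)}_{p,0}\le C_p\tn{\T f-\Delta_vf}_{p,0}.
\end{equation}

\begin{lemma}\label{MR}
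Let $p\in\{2,3,4,20\}$ and $\sup_t\|u\|_{\infty,8}\le2\eps_*$. Suppose that $f(0)=0$ and that $f,\nabla_v^2f,\T f$ lie in $L^p(L^p_l)$ for all $l$. Then, uniformly in $T$,
\[
\tn{(\nabla_vf,\nabla_v^2f,\T f,|D_x|^{2/3}f)}_{p,m}\lesssim\tn{(\T f-A:\nabla_v^2f,\ f)}_{p,m+8}.
\]
\end{lemma}
\begin{proof}
On the ball $|v-v_0|\le\eps_*/\langle v_0\rangle$, put $A_0=2\sigma(v_0)$. Then $|(A-A_0)\zeta\cdot\zeta|\lesssim\eps_*A_0\zeta\cdot\zeta$. Apply \eqref{Kol} to a cutoff of $f$ to this ball, in the variables $A_0^{-1/2}x$, $A_0^{-1/2}v$. The term $(A-A_0):\nabla_v^2$ is absorbed if $\eps_*$ is small.

Returning to the original variables costs at most $\langle v_0\rangle^3$. For $|D_x|^{2/3}$ we use here that its $L^p$ norm is equivalent to the supremum of those of $|e\cdot D_x|^{2/3}$ over $|e|=1$. The commutator with the cutoff is $O(\jv|\nabla_vf|+\jv^2|f|)$. Summing over a partition of unity, we get the claim with the extra term $\tn{\nabla_vf}_{p,m+4}$ on the right. This term is absorbed by \eqref{GN}.
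\end{proof}

The word \emph{spectrum} refers to the Fourier transform in $x$, with dual variable $\xi$. For $\lambda\in2^{\mathbb Z}$, $f_\lambda$ is the part of $f$ with spectrum in $\lambda/2<|\xi|\le\lambda$. Fix a smooth $\chi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We put $f^L=\chi(D_x)f$ and $f^H=f-f^L$. We write $J[f]=\int(1,v)(f_+-f_-)dv$.

\begin{lemma}\label{av}
Let $1\le p\le2$. Suppose $f(0)=0$, $f$ has spectrum in $|\xi|\ge1$, and $(\T+|D_x|^{2/3})f=S$. Then $\|J[f]\|_{\ell^p(H^{5/6})}\lesssim\|S\|_{\ell^p(L^2_3)}$. If $S=q_1E\cdot v\mu$, then for every $m$
\[
\|f\|_{\ell^p(\mathcal H_m)}+\||D_x|^{2/3}f\|_{\ell^p(L^2_m)}+\|J[f]\|_{\ell^p(H^{5/6})}\lesssim\|E\|_{\ell^p(H^{-1/6})}.
\]
\end{lemma}
\begin{proof}
The map $S\mapsto f$ is causal. It therefore suffices to prove the bounds in $L^2(e^tdt)$ and then to split $S$ into unit time intervals.

After Fourier transform in $(t,x)$, $e^{t/2}f$ is obtained from $e^{t/2}S$ by multiplication with
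\[
\mathsf m=\big(i(\tau+v\cdot\xi)+|\xi|^{2/3}-\tfrac12\big)^{-1}.
\]
We have $\int\jv^{-4}|\mathsf m|^2dv\lesssim|\xi|^{-5/3}$ and $|\nabla_v^i\mathsf m|\lesssim|\xi|^{i/3}|\mathsf m|$. These give all the bounds except the last one on $J[f]$. In that case $\hat J$ is the convolution in time of $\hat E$ with $e^{-t|\xi|^{2/3}}\psi(t\xi)$, where $\psi$ is a Schwartz function. This kernel has norm $O(|\xi|^{-1})$ in $L^1(e^{t/2}dt)$.
\end{proof}

\begin{lemma}\label{Str}
Let $Z$, with spectrum in $|\xi|\ge1$, solve Maxwell's equations with source $J$ on $I=[t_0,t_1]$. Put $\mathsf S_r=\|Z(t_0)\|_{H^r}+\|J\|_{L^1(I;H^r)}$. Then $\sup_I\|Z\|_{H^r}\lesssim\mathsf S_r$, and
\[
\|Z\|_{L^{2p}(I\times\R^3)}\lesssim\mathsf S_{3/2-2/p}\qquad(2\le p<\infty).
\]
Suppose also that $Z=Z_\lambda$, $1\le\nu\le\lambda$ and $q>2$. Let $P_{\mathsf Q}$ be the Fourier projections onto a grid of cubes of side $\nu$. Then
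\begin{equation}\label{KT}
\Big\|\Big(\sum_{\mathsf Q}\|P_{\mathsf Q}Z\|^2_{L^\infty_x}\Big)^{1/2}\Big\|_{L^q(I)}\lesssim\lambda^{1/q}\nu^{3/2-2/q}\,\mathsf S_0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $e=\xi/|\xi|$, and let $\perp,\parallel$ refer to this direction. With $z_\pm=\hat E_\perp\pm e\times\hat B$, we have
\begin{equation}\label{half}
(\partial_t\mp i|\xi|)z_\pm=-\hat j_\perp,\qquad(\partial_t-i|\xi|)\hat E_\parallel=-\hat j_\parallel-e\hat\rho .
\end{equation}
By Duhamel's formula it is enough to treat $e^{\pm it|D|}$. The first two bounds are then the energy and Strichartz inequalities \cite{KeT}.

The last bound is the estimate of \cite{KT}. On a cube at frequency $\lambda$, the smoothly localized kernel of $e^{it|D|}$ is $O(\nu^3(1+|t|\nu^2/\lambda)^{-1})$. The $TT^*$ argument and Young's inequality give \eqref{KT} for one cube, and the cubes are orthogonal in $L^2$.
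\end{proof}

From now on $\frac34<s<\frac56$ and $\theta=\frac58-\frac s2$, so that $1-s<\theta<\frac14$. Define
\[
\|\phi\|_{\mathcal N}=\big\|\min(|\xi|^\theta,|\xi|^{1/2})\hat\phi\big\|,\qquad M(t)=\sup_{\|\phi\|_{\mathcal N}\le1}\big\||Z(t)|\phi\big\|,\qquad[f]=\sup_\lambda\lambda^{1/4}\tn{f_\lambda}.
\]
For functions of $(x,v)$, the norm $\mathcal N$ includes the $L^2_v$ norm. Note that $\|f\|_{L^2(\mathcal N)}\lesssim[f]$. The next lemma is the key to the paper. In it $Z$ is an arbitrary function of $(t,x)$, and the time interval is arbitrary.

\begin{lemma}\label{key}
Let $\|M\|_{L^2}\le1$, $R\ge1$ and $1\le L\le R^{3/2}$. Suppose that $f\ge0$, that $f$ and its first derivatives are square integrable, and that
\[
\T f\le\nabla_v\cdot H+H_0+|Z|W
\]
in the sense of distributions, where
\[
\sup_t\|f\|\le\mathsf e,\qquad\tn{(f,\nabla_vf,W)}\le L\mathsf e,\qquad\tn{(H,H_0)}\le R\mathsf e/L .
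\]
Then $[f]\lesssim R\mathsf e$.
\end{lemma}
\begin{proof}
Take $\mathsf e=1$, fix $\lambda$, and put $r=\lambda^{-1/4}R/L$. If $r\ge1$, then $\tn{f_\lambda}\le L\le\lambda^{-1/4}R$. So let $r<1$ and put
\[
\tau=\frac1{\lambda r}=\lambda^{-3/4}\frac LR=\lambda^{-1/2}\frac{rL^2}{R^2}\le\lambda^{-1/2}R,\qquad M_*=\frac{\lambda^{1/4}}R .
\]

Divide $\R$ into intervals of length $\tau$. Call one of them good if it lies in $[0,T]$ and $\int M^2\le M_*^2\tau$ on it. The bad intervals that meet $[0,T]$ have total length at most $M_*^{-2}+2\tau\lesssim\lambda^{-1/2}R^2$. Let $\zeta(t)=\min\{1,\tau^{-1}\operatorname{dist}(t,\text{bad intervals})\}$, and extend $\tilde f=\zeta f$ by zero. Then
\[
\tn{f-\tilde f}^2+\tau\int|\zeta'|dt\lesssim\lambda^{-1/2}R^2 .
\]

Let $\mathcal G=e^{\Delta_x/\lambda^2}$ and $U_\tau\phi(t,x,v)=\phi(t+\tau,x+\tau v,v)$. The group $U_\tau$ is unitary on $L^2(\R^7)$, has generator $\T$, and commutes with $\mathcal G$. Hence, with norms and inner products taken over $\R^7$,
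\[
\tfrac12\tn{\mathcal G^{1/2}(U_\tau\tilde f-\tilde f)}^2=\int_0^\tau(\T\tilde f,\phi_{\tau'})d\tau',\qquad\phi_{\tau'}=\mathcal GU_{\tau'}\tilde f\ge0 .
\]
Since $\phi_{\tau'}\geq 0$, we may insert the inequality for $f$. We have $\tn{\phi_{\tau'}}\le L$ and
\[
\tn{\nabla_v\phi_{\tau'}}\le L+\tau\tn{\nabla_x\mathcal Gf}\lesssim L+\tau\lambda^{3/4}[f]=L+L[f]/R .
\]
So $H$ and $H_0$ contribute $O(\tau(R+[f]))$. The term $\zeta'f$ contributes at most $\tau\int|\zeta'|$. The last term contributes at most
\[
\int\zeta(t)M(t)\|W(t)\|\int_0^\tau\|\tilde f(t+\tau')\|_{\mathcal N}d\tau'dt\lesssim\tau M_*\tn W\,\|f\|_{L^2(\mathcal N)}\lesssim\lambda^{-1/2}\frac{L^2}{R^2}[f],
\]
by the Cauchy-Schwarz inequality on each good interval. Altogether,
\[
\tn{\mathcal G^{1/2}(U_\tau\tilde f-\tilde f)}^2\lesssim\lambda^{-1/2}R(R+[f]).
\]

Let $V_w$ be translation by $w$ in $v$, with $|w|=r$. Then $\tn{V_w\tilde f-\tilde f}\le rL=\lambda^{-1/4}R$. The operator $U_{-\tau}V_{-w}U_\tau V_w$ is a translation in $x$ by $\pm\tau w$, which has length $1/\lambda$. Its four factors are unitary and commute with $\mathcal G$. Therefore
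\[
\tn{\mathcal G^{1/2}(\tilde f(\cdot+y)-\tilde f)}^2\lesssim\lambda^{-1/2}R(R+[f])\qquad\text{for }|y|=1/\lambda .
\]
Taking $y$ along the three axes and using Plancherel's theorem, we find $\lambda^{1/2}\tn{f_\lambda}^2\lesssim R(R+[f])$. Since $[f]$ is finite, the supremum over $\lambda$ gives the claim.
\end{proof}

\section{Energy estimates}

All constants in this section are independent of $T$. We fix
\[
\delta=\frac{s-3/4}{25},\quad\eta=\min\Big\{\frac\delta6,\frac{5/6-s}4\Big\},\quad\frac1{p_0}=s+\frac16+\eta,\quad\frac1{p_1}=s+\frac16-\eta,\quad\omega(t)=\min(t,1)^{\frac12+\eta}.
\]
Thus $1<p_0<p_1<2$.

The first two lemmas concern one Fourier mode $\xi\ne0$, and we omit the hats. The mode solves Maxwell's equations, including the constraints, together with
\begin{equation}\label{mode}
g'+iv\cdot\xi g=\mathcal Lg+q_1E\cdot v\mu+\nabla_v\cdot G .
\end{equation}
The \emph{field-free} equation is $g'+iv\cdot\xi g=\mathcal Lg$. We write $(\cdot|\cdot)$ for the Hermitian product. Part (i) of the next lemma is the usual moment argument, as in \cite{DS,Duan,LZ}.

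\begin{lemma}\label{inter}
(i) For $|\xi|\le2$ there is a quadratic form $\mathcal I=O(|g|_8^2+|Z|^2)$ with
\[
\mathcal I'+\kappa\big(|\xi|^2|\PP g|^2+|E|^2+|\xi|^2|B|^2\big)\lesssim|\IP g|_8^2+|G|_8^2 .
\]
(ii) For $|\xi|\ge1$ and $G=0$ there is a quadratic form $\mathcal I=O(|g|_\mu^2+|Z|^2)$ with
\[
\mathcal I'+\kappa\big(|\PP g|^2+|\xi|^{-1}|Z|^2\big)\lesssim|\IP g|_*^2 .
\]
The same holds for the field-free equation, with $Z$ omitted.
\end{lemma}
\begin{proof}
Write $\PP_+g+\PP_-g=(\mathsf a+\mathsf b\cdot v+\mathsf c(|v|^2-3))\mu$, and note that $\PP_+g-\PP_-g=\rho\mu$. The moments $j$, $\Theta=\int(|v|^2-5)vu\,dv$ and $\Sigma=\int(v\otimes v-\frac13|v|^2I)u\,dv$ depend only on $\IP g$. Let $\mathsf r=\langle\xi\rangle|\IP g|_8+|G|_8$. Up to errors $O(\mathsf r)$,
\begin{gather*}
\mathsf a'=-i\xi\cdot\mathsf b,\quad\mathsf b'=-i\xi(\mathsf a+2\mathsf c),\quad\mathsf c'=-\tfrac i3\xi\cdot\mathsf b,\quad\rho'=0,\quad j'=2E-i\xi\rho,\\
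\Theta'=-10i\xi\mathsf c,\quad\Sigma'=-i\big(\xi\otimes\mathsf b+\mathsf b\otimes\xi-\tfrac23(\xi\cdot\mathsf b)I\big).
\end{gather*}
Gauss's law gives $(E|i\xi\rho)=-|\rho|^2$. Hence, for small $\kappa_1$,
\[
\mathcal I_1=\langle\xi\rangle^{-2}\re\big\{(\Theta|i\xi\mathsf c)+(\Sigma|i\xi\otimes\mathsf b)+\kappa_1(\mathsf b|i\xi\mathsf a)+(j|i\xi\rho)\big\}
\]
satisfies $\mathcal I_1'+\kappa|\xi|^2\langle\xi\rangle^{-2}|\PP g|^2\lesssim\langle\xi\rangle^{-2}\mathsf r^2$, with or without the field. We also have
\begin{equation}\label{EB}
\re(j|E)'=2|E|^2+|\rho|^2+O\big(\mathsf r|E|+\mathsf r|\xi||B|+\mathsf r^2\big),\qquad (E|i\xi\times B)'=|\xi|^2\big(|B|^2-|E_\perp|^2\big)-(j|i\xi\times B).
\end{equation}
So (i) holds with $\mathcal I=\mathcal I_1-\re\{(j|E)+\kappa_1(E|i\xi\times B)\}$.

For (ii), put $v_1=v\cdot\xi/|\xi|$ and
\[
\phi_\pm=v_\perp\exp\big(-|\xi|^{2/3}(v_1\pm1)^2\big),\qquad n_\pm=\int\phi_\pm(g_+-g_-)dv .
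\]
We have $|\xi|(v_1\pm1)\phi_\pm=-\frac12|\xi|^{1/3}\partial_{v_1}\phi_\pm$, $|\mu^{1/4}\phi_\pm|\lesssim|\xi|^{-1/6}$ and $|\mu^{1/4}\nabla_v\phi_\pm|\lesssim|\xi|^{1/6}$. One integration by parts in the transport term and one in the collision term give
\[
n_\pm'=\pm i|\xi|n_\pm+c_\xi E_\perp+O(|\xi|^{1/6}|g|_*).
\]
Here $c_\xi\sim|\xi|^{-1/3}$ is positive and is the same for both signs. By \eqref{half} and $z_++z_-=2E_\perp$,
\[
\re\sum_\pm(n_\pm|z_\pm)'=2c_\xi|E_\perp|^2+O\big(|\xi|^{1/6}|g|_*|Z|+|g|_*^2\big).
\]
Together with \eqref{EB} and $|E_\parallel|=|\rho|/|\xi|$, this shows that
\[
\mathcal I_2=-\re\Big\{|\xi|^{-2/3}\sum_\pm(n_\pm|z_\pm)+\kappa_1|\xi|^{-3}(E|i\xi\times B)\Big\}
\]
satisfies $\mathcal I_2'+\kappa|\xi|^{-1}|Z|^2\lesssim|g|_*^2$. Take $\mathcal I=\mathcal I_1+\kappa_2\mathcal I_2$ with $\kappa_2$ small.
\end{proof}

Split $\mathcal L=\mathcal A+\mathcal B$ with $\mathcal B=2Q(\mu,\cdot)-C_0\mathbf 1_{|v|\le R_0}$. By \eqref{wcoer} we can choose $C_0,R_0$ so that
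\begin{equation}\label{B}
\re\int\jv^{2m}\bar g\,\mathcal Bg\,dv\le-\kappa|g|^2_{\sigma,m}\quad(2\le m\le22),\qquad|\jv^2\mathcal Ag|_\mu\lesssim|g|_3 .
\end{equation}

\begin{lemma}\label{decay}
Let $|\xi|\ge1$ and $G=0$. Solutions of \eqref{mode} and Maxwell's equations satisfy
\[
|g(t)|_\mu+|Z(t)|\lesssim(1+t/|\xi|)^{-2}\big(|\jv^2g(0)|_\mu+|Z(0)|\big).
\]
Solutions of the field-free equation satisfy $|g(t)|_{16}\lesssim(1+t)^{-2}|g(0)|_{22}$.
\end{lemma}
\begin{proof}
By \eqref{coer} and Lemma \ref{inter}(ii), $\mathcal E_0=|g|_\mu^2+|Z|^2+\kappa\mathcal I$ obeys
\[
\mathcal E_0'+\kappa(|g|_*^2+|\xi|^{-1}|Z|^2)\le0 .
\]
For $l=\frac12,1,\frac32,2$ put $\mathcal E_l=\mathcal E_0+\kappa_l|\xi|^{-1}|\jv^lg|_\mu^2$ with $\kappa_l$ small. The second bound in \eqref{coer} gives $\mathcal E_l'+\kappa|\xi|^{-1}\mathcal E_{l-1/2}\le0$. All these functionals decrease, so $\mathcal E_{l-1/2}(t)\lesssim(1+t/|\xi|)^{-1}\mathcal E_l(0)$. Four such steps prove the first claim.

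For the field-free semigroup $\mathcal S$, the same argument gives $|\mathcal S(t)g|_\mu\lesssim(1+t)^{-2}|\jv^2g|_\mu$. For the semigroup $\mathcal S_{\mathcal B}$ of $\mathcal B-iv\cdot\xi$, it gives $|\mathcal S_{\mathcal B}(t)g|_{16}\lesssim(1+t)^{-2}|g|_{22}$, by \eqref{B}. Now use $\mathcal S=\mathcal S_{\mathcal B}+\mathcal S*\mathcal A\mathcal S_{\mathcal B}$.
\end{proof}

\begin{lemma}\label{high}
Let $1\le p\le2$. Suppose $f(0)=0$, $f$ has spectrum in $|\xi|\ge1$, and $\T f=\mathcal Lf+q_1E\cdot v\mu+S$ for given regular $E$ and $S$. Then
\[
\|f\|_{\ell^p(\mathcal H_8)}+\|J[f]\|_{\ell^p(H^{5/6})}\lesssim\|S\|_{\ell^p(L^2_{22})}+\|E\|_{\ell^p(H^{-1/6})}.
\]
\end{lemma}
\begin{proof}
Subtract the solution $f^a$ of $(\T+|D_x|^{2/3})f^a=q_1E\cdot v\mu$, $f^a(0)=0$. This replaces $q_1E\cdot v\mu$ by the source $(|D_x|^{2/3}+\mathcal L)f^a$. By Lemma \ref{av} we may thus assume $E=0$.

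Duhamel's formula and Lemma \ref{decay} bound $f$ in $\ell^p(L^2_{16})$. Apply Lemma \ref{MR} with $A=2\sigma$ on each $I_{n-1}\cup I_n$, using a cutoff in time. This bounds $\nabla_vf$, $\nabla^2_vf$, $\T f$ and $|D_x|^{2/3}f$ in $\ell^p(L^2_8)$. Lemma \ref{av} then bounds $J[f]$.
\end{proof}

Let now $(g,Z)$ be a regular solution on $[0,T]$. We write
\[
g=g^\flat+h,\qquad g^\flat=\PP g^L,\qquad\mathbf N=\nabla_v\cdot G,\qquad G_\pm=a[u]\nabla_vg_\pm-b[u]g_\pm\mp Kg_\pm .
\]
The norm that we propagate is
\begin{align*}
X(T)={}&\sup_t\big(\|g^\flat\|+\|Z\|_{H^s}\big)+\tn{(h,\nabla_xg^\flat)}_8+\|(E,\nabla_xB^L,B^H)\|_{L^2(H^{s-1/2})}\\
&+\|M\|_{L^2}+\Big(\sum_n\|Z^H\|^2_{L^4(I_n\times\R^3)}\Big)^{1/2}+\|\omega g^H\|_{\ell^{p_1}(\mathcal H_0)} .
\end{align*}
It is continuous in $T$. The next lemma is a purely linear estimate.

\begin{lemma}\label{lin}
We have $X\lesssim\mathsf Y$, where
\[
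\mathsf Y=\|g_0\|_{22}+\|Z_0\|_{H^s}+\tn G_{24}+\|\PP\mathbf N^L\|_{L^1(L^2)}+\|\omega\mathbf N^H\|_{\ell^{p_0}(L^2_{22})}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: low frequencies.} Fix a mode $|\xi|\le2$ of $(g^L,Z^L)$. Let $g_1$ solve $g_1'+iv\cdot\xi g_1=\mathcal Bg_1+\mathbf N$ with $g_1(0)=g(0)$. By \eqref{B},
\[
\sup_t|g_1|_{10}^2+\int|g_1|_8^2dt\lesssim|g(0)|_{10}^2+\int|G|^2_{12}dt .
\]
The function $g_2=g-\IP g_1$ satisfies $g_2(0)=\PP g(0)$, $\PP g_2=\PP g$ and
\[
g_2'+iv\cdot\xi g_2=\mathcal Lg_2+q_1E\cdot v\mu+\IP\mathcal Ag_1+\PP\mathbf N+[iv\cdot\xi,\PP]g_1 .
\]
The current of $g$ is the sum of the currents of $g_1$ and $g_2$. So \eqref{coer} gives
\[
\big(|g_2|_\mu^2+|Z|^2\big)'+\kappa|\IP g_2|_*^2\lesssim|g_1|_8\big(|\IP g_2|_*+|\xi||\PP g|+|E|\big)+|\PP\mathbf N||g_2|_\mu .
\]
Add a small multiple of the inequality in Lemma \ref{inter}(i) and integrate in $t$. Then integrate in $\xi$, using Minkowski's inequality for the last term. We obtain
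\[
\sup_t\big(\|g^\flat\|+\|Z^L\|\big)+\tn{(\IP g^L,\nabla_xg^\flat)}_8+\|(E^L,\nabla_xB^L)\|_{L^2(L^2)}\lesssim\mathsf Y .
\]
It remains to treat $(g^H,Z^H)$. In Steps 2 and 3 we drop the superscript $H$.

\emph{Step 2: times $t\le1$.} Use \eqref{en} with $u=0$ and $K=0$, together with Maxwell's equations and Gronwall's lemma. This gives $\sup_{t\le1}(\|g\|_{22}+\|Z\|)\lesssim\mathsf Y$. Since $\omega'\in L^2$, Lemmas \ref{MR} and \ref{av} applied to $\omega g$ give
\[
\|\omega g\|_{L^2(I_0;\mathcal H_8)}+\|\omega J\|_{L^2(I_0;H^{5/6})}\lesssim\mathsf Y .
\]
Split $I_0$ at $t=1/\lambda$. We get $\|J_\lambda\|_{L^1(I_0;L^2)}\lesssim\lambda^{-5/6+\eta}\mathsf Y$. Put
\[
\mathsf a_\lambda=\|Z_\lambda(0)\|+\lambda^{-s-\eta}\mathsf Y,\qquad\text{so that}\qquad\sum_{\lambda\ge2}\lambda^{2s}\mathsf a_\lambda^2\lesssim\mathsf Y^2 .
\]
Since $s+2\eta\le\frac56$, we have shown that
\begin{equation}\label{short}
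\sup_{t\le1}\|Z_\lambda\|+\|J_\lambda\|_{L^1(I_0;L^2)}\lesssim\mathsf a_\lambda .
\end{equation}

\emph{Step 3: times $t\ge1$.} Let $\zeta(t)$ be smooth, equal to $0$ for $t\le\frac12$ and to $1$ for $t\ge1$. Let $g^{(1)}$ solve
\[
\T g^{(1)}=\mathcal Lg^{(1)}+\zeta\mathbf N+\zeta'g,\qquad g^{(1)}(0)=0 .
\]
Put $J^{(1)}=J[g^{(1)}]$ and $E^{(1)}=\nabla_x\Delta_x^{-1}\rho^{(1)}$. By Step 2, the source is $O(\mathsf Y)$ in $\ell^{p_0}(L^2_{22})$. So Lemma \ref{high} gives $\|J^{(1)}_\lambda\|_{\ell^{p_0}(L^2)}\lesssim\lambda^{-5/6}\mathsf Y$.

The triple $(\zeta g-g^{(1)},\zeta E-E^{(1)},\zeta B)$ has zero data and satisfies the constraints. It solves the linear system of Lemma \ref{decay} with the source
\[
\big(q_1E^{(1)}\cdot v\mu,\ \zeta'E_\perp-j^{(1)}_\perp,\ \zeta'B\big),
\]
which also satisfies the constraints. Therefore
\[
\|\zeta Z_\lambda(t)\|\lesssim\|J^{(1)}_\lambda(t)\|+\int_0^t\Big(1+\frac{t-t'}\lambda\Big)^{-2}\big(\|J_\lambda^{(1)}\|+\|\zeta'Z_\lambda\|\big)dt' .
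\]
Since $\frac16-\frac1{p_0}=-s-\eta$, Young's inequality and \eqref{short} give
\begin{equation}\label{Zp}
\|Z_\lambda\|_{\ell^p(L^2)}\lesssim\lambda^{1/p}\mathsf a_\lambda\qquad(p_0\le p\le2).
\end{equation}
The case $p=2$ bounds $Z$ in $L^2(H^{s-1/2})$. Lemma \ref{high}, applied to $\zeta g$ and to $\zeta g_\lambda$, now yields
\begin{equation}\label{Jp}
\|\zeta g\|_{\ell^{p_1}(\mathcal H_8)}\lesssim\mathsf Y+\sum_\lambda\lambda^{s-\eta}\mathsf a_\lambda\lesssim\mathsf Y,\qquad\|\zeta J_\lambda\|_{\ell^{p_0}(L^2)}\lesssim\lambda^{1/p_0-1}\mathsf a_\lambda .
\end{equation}
With Step 2, this bounds all the norms of $g^H$ that occur in $X$.

\emph{Step 4: Strichartz norms.} For $\lambda\ge2$ let
\[
\mathcal J_i=[i\lambda,(i+1)\lambda]\cap[0,T],\qquad\mathsf S^i=\|Z^H_\lambda(i\lambda)\|+\|J^H_\lambda\|_{L^1(\mathcal J_i;L^2)} .
\]
For $i\ge1$, Maxwell's equations give
\[
\|Z^H_\lambda(i\lambda)\|\le\lambda^{-1/2}\|Z^H_\lambda\|_{L^2(\mathcal J_{i-1};L^2)}+\|J^H_\lambda\|_{L^1(\mathcal J_{i-1};L^2)} .
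\]
So \eqref{short}, \eqref{Zp}, \eqref{Jp} and H\"older's inequality give $\sum_i(\mathsf S^i)^2\lesssim\mathsf a_\lambda^2$.

Apply Lemma \ref{Str} on each $\mathcal J_i$. First, $\sup_t\|Z^H_\lambda\|\lesssim\mathsf a_\lambda$, which bounds $Z^H$ in $L^\infty(H^s)$. Second, $\mathcal J_i$ contains at most $\lambda$ unit intervals, so
\[
\Big(\sum_n\|Z^H_\lambda\|^2_{L^4(I_n\times\R^3)}\Big)^{1/2}\lesssim\lambda^{1/4}\lambda^{1/2}\mathsf a_\lambda\lesssim\lambda^{3/4-s}\mathsf Y .
\]
This is summable in $\lambda$. Third, let $M_{\lambda,\nu}(t)$ be the square function in \eqref{KT} for $Z^H_\lambda$ and cubes of side $\min(\lambda,\nu)$. By almost orthogonality, $\|Z^H_\lambda\phi_\nu\|\lesssim M_{\lambda,\nu}\|\phi_\nu\|$. By \eqref{KT} and H\"older's inequality on $\mathcal J_i$,
\[
\sum_\lambda\|M_{\lambda,\nu}\|_{L^2}\lesssim\sum_\lambda\lambda^{1/2-s}\min(\lambda,\nu)^{3/2-2/q}\mathsf Y\lesssim\nu^{2-s-2/q}\mathsf Y .
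\]
Choose $q>2$ with $2-s-2/q<\theta$. The $L^6$ and $L^\infty$ norms of $Z^L$ are $O(\|\nabla_xZ^L\|)$. The $L^3$ and $L^\infty$ norms of the part $|\xi|\le1$ of $\phi$ are $O(\|\phi\|_{\mathcal N})$. Hence
\[
M\lesssim\|\nabla_xZ^L\|+\|Z^H\|+\sum_{\lambda,\nu\ge2}\nu^{-\theta}M_{\lambda,\nu},
\]
and $\|M\|_{L^2}\lesssim\mathsf Y$.
\end{proof}

We turn to the nonlinear estimates. Let $C_1=C_1(s)$ be the exponent in \eqref{DG} below. Put
\[
m_1=\max(m,13/\eta),\qquad m_2=m_1+20,\qquad k=2+(m_2+C_1)/\delta,\qquad\eps=Y_0+X(T).
\]
For the rest of this section we make the a priori assumption
\begin{equation}\label{ap}
\eps':=\eps+\sup_{t\le T}\|g\|_{\infty,8}\le\eps_1,
\end{equation}
where $\eps_1$ is small in terms of $s,\gamma,m$.

Since $\mathcal Lg^\flat=0$, the function $h$ solves
\begin{equation}\label{h}
\T h_\pm\pm K\cdot\nabla_vh_\pm=Q(2\mu+u,h_\pm)+S_\pm,
\end{equation}
where
\[
S_\pm=\pm E\cdot v\mu+Q(h_++h_-,\mu)+Q(u,g^\flat_\pm)\mp K\cdot\nabla_vg^\flat_\pm-\T g_\pm^\flat .
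\]
The collision invariants give $|\PP\mathbf N|\lesssim|Z||J|$. Also $j$ is the current of $h$, and $\rho=\nabla_x\cdot E^L+\int(h_+-h_-)dv$. Hence $\|J\|_{L^2(L^2)}\lesssim X$. Next, $\partial_tg^\flat=\PP(\mathbf N-v\cdot\nabla_xg)^L$. We use Bernstein's inequalities in the forms
\[
\|f^L\|_{L^\infty_x}\lesssim\|\nabla_xf^L\|_{L^2_x},\qquad\|f^L\|_{L^2_x}\lesssim\|f\|_{L^1_x}.
\]
With Lemma \ref{coef}, they give
\begin{equation}\label{S}
\tn{\mu^{-1/2}S}+\tn{\partial_tg^\flat}\lesssim\eps,\qquad|S|\lesssim|Z|+\eps' .
\end{equation}
The time derivatives of $\nabla_xg^\flat$, of $\nabla_xZ^L$ and of $\|Z^H\|$ are $O(\eps)$ in $L^2$. Therefore
\begin{equation}\label{sup}
\sum_n\sup_{I_n}\big(\|\nabla_xg^\flat\|+\|\nabla_xZ^L\|+\|Z^H\|\big)^2\lesssim\eps^2 .
\end{equation}

\begin{lemma}\label{weight}
Let $y_n^2=\sup_{I_n}\|h\|_{k-2}^2+\int_{I_n}\|\nabla_vh\|^2_{k-2}dt$. Then
\[
\sup_t\|h\|_k^2+\int_0^T\|h\|^2_{\sigma,k}dt+\sum_ny_n^2\lesssim\eps^2 .
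\]
\end{lemma}
\begin{proof}
Let $\mathcal V=\iiint|E|\jv^{2k-1}h^2$. By \eqref{wcoer}, \eqref{S} and $\tn h\le X$,
\begin{equation}\label{w1}
\sup_t\|h\|_k^2+\int_0^T\|h\|^2_{\sigma,k}dt\lesssim\eps^2+\mathcal V .
\end{equation}
For $R=1,2,4,\dots$ let $\psi_R=R^k\chi_R$. Here the $\chi_R\geq0$ are the usual radial cutoffs to $\jv\sim R$, with $\sum\chi_R^2\sim1$. Put
\[
\mathsf e_R^2=\|\psi_Rh(0)\|^2+\iiint_{v\in\operatorname{supp}\psi_R}\Big\{\jv^{2k}\Big(\sigma\nabla_vh\cdot\nabla_vh+\jv^\gamma h^2+\frac{|E|}{\jv}h^2\Big)+\frac{S^2}\mu\Big\}.
\]
By \eqref{w1}, $\sum_R\mathsf e_R^2\lesssim\eps^2+\mathcal V$. By \eqref{id} with $w=\psi_R$, we have $\sup_t\|\psi_Rh\|\lesssim\mathsf e_R$.

Let $f=\psi_R|h_\pm|$ and $\Gamma=A\nabla_v|h_\pm|-b[2\mu+u]|h_\pm|$. Kato's inequality for \eqref{h} gives
\[
\T f\le\nabla_v\cdot(\psi_R\Gamma)+\big(\psi_R|S|-\nabla_v\psi_R\cdot\Gamma\big)+|Z|\,\psi_R\big(|\nabla_vh_\pm|+|v\times\nabla_vh_\pm|\big).
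\]
Take $L=R^{-\gamma/2}\le R^{3/2}$. On the support of $\psi_R$, Lemma \ref{coef}(ii) gives
\[
|\Gamma|\lesssim\frac RL\big(|\sigma^{1/2}\nabla_vh|+R^{\gamma/2}|h|\big),\qquad|\nabla_vh|+|v\times\nabla_vh|\lesssim L|\sigma^{1/2}\nabla_vh| .
\]
So Lemma \ref{key} applies with $\mathsf e=C\mathsf e_R$, and $[f]\lesssim R\mathsf e_R$. It follows that
\[
\mathcal V\lesssim\sum_{R,\pm}R^{-1}\|M\|_{L^2}\,\sup_t\|\psi_Rh_\pm\|\,\big[\psi_R|h_\pm|\big]\lesssim\eps_1\sum_R\mathsf e_R^2\lesssim\eps_1(\eps^2+\mathcal V).
\]
Hence $\mathcal V\lesssim\eps^2$. To bound $y_n$ for $n\ge1$, integrate \eqref{en} with weight $k-2$ from a time in $I_{n-1}$, and average over that time.
\end{proof}

\begin{lemma}\label{Linf}
The sequence $\mathsf b_n=\sup_{I_n}\|g\|_{\infty,m_2}$ satisfies $\|\mathsf b\|_{\ell^{2/\delta}}\lesssim\eps$.
\end{lemma}
\begin{proof}
Fix $n$ and $v_0$. Let $R=\langle v_0\rangle$, $I=I_{n-1}\cup I_n$, and let $\mathsf B_r$ be the ball of radius $r$ about $v_0$. Put
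\[
y^2=\sup_I\|h\|^2_{L^2(\R^3\times\mathsf B_2)}+\|\nabla_vh\|^2_{L^2(I\times\R^3\times\mathsf B_2)}.
\]
By Lemma \ref{weight}, $y\lesssim\eps'$. We claim that
\begin{equation}\label{DG}
\sup_{I_n\times\R^3\times\mathsf B_1}|h|\lesssim\mathbf 1_{n=0}\sup_{\R^3\times\mathsf B_2}|h(0)|+R^{C_1}y^\delta\eps'^{\,1-\delta}.
\end{equation}
We prove the upper bound for one component, still called $h$. The lower bound is proved in the same way.

Let $d>0$, with $d\ge\sup_{\R^3\times\mathsf B_2}|h(0)|$ if $n=0$. Put $d_i=(2-2^{-i})d$ and $\Lambda=1+\eps'/d$. Take cutoffs $\psi_i(t,v)$, supported in $v\in\mathsf B_2$ and equal to $1$ on $I_n\times\mathsf B_1$. We require $\psi_i=1$ on $\operatorname{supp}\psi_{i+1}$, and derivatives of size $O(2^i)$. They vanish at $t=n-1$ if $n\ge1$, and do not depend on $t$ if $n=0$. Set
\[
f_i=\psi_i(h-d_i)_+,\qquad\mathcal U_i=\sup_I\|f_i\|^2+\int_I\|\psi_i\nabla_v(h-d_i)_+\|^2dt .
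\]
Then $\mathcal U_0\le y^2$. Where $\psi_{i+1}>0$ and $h>d_{i+1}$, we have
\begin{equation}\label{lev}
1\le2^{i+1}f_i/d,\qquad h\lesssim2^if_i .
\end{equation}
With $b,c$ evaluated at $2\mu+u$, the function $\tilde h=(h-d_{i+1})_+$ satisfies
\begin{equation}\label{sub}
\T\tilde h\pm K\cdot\nabla_v\tilde h\le\nabla_v\cdot(A\nabla_v\tilde h)-b\cdot\nabla_v\tilde h+C(h+|Z|+\eps')\mathbf 1_{\tilde h>0}.
\end{equation}
In what follows the exponents of $R$ are absolute constants. Test \eqref{sub} with $\psi_{i+1}^2\tilde h$ and use \eqref{lev}. This gives
\begin{equation}\label{DG1}
\mathcal U_{i+1}\le C^{i+1}R^C\Lambda\iiint\big(1+|Z|/\eps'\big)f_i^2 .
\end{equation}

Next multiply \eqref{sub} by $\psi_{i+1}$. We apply Lemma \ref{key} to $f_{i+1}$, with both of its parameters $R,L$ equal to $1$, with $Z/\eps'$ in place of $Z$, and with
\[
H=\psi_{i+1}A\nabla_v\tilde h,\qquad W=C\psi_{i+1}\big(R|\nabla_v\tilde h|+\eps'\mathbf 1_{\tilde h>0}\big).
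\]
All other terms go into $H_0$. By \eqref{lev}, the hypotheses hold with $\mathsf e=C^{i+1}R^C\Lambda\,\mathcal U_i^{1/2}$. For $\theta'=\frac12(\theta+\frac14)$ we conclude that
\[
\|f_{i+1}\|_{L^2(I;H^{\theta'}(\R^6))}\le C^{i+1}R^C\Lambda\,\mathcal U_i^{1/2}.
\]
At each time, the set $\{f_{i+1}>0\}$ has measure at most $4^{i+1}\mathcal U_i/d^2$. By H\"older's and Sobolev's inequalities and interpolation,
\[
\|f_{i+1}\|_{H^\theta(\R^6)}\lesssim(4^{i+1}\mathcal U_i/d^2)^{\delta_0}\|f_{i+1}\|_{H^{\theta'}(\R^6)},\qquad\delta_0=\frac{\theta'-\theta}6=\frac{s-3/4}{24}.
\]
We also have $\iint(1+|Z|/\eps')f_{i+1}^2\le(1+M/\eps')\|f_{i+1}\|\,\|f_{i+1}\|_{H^\theta(\R^6)}$. Inserting this in \eqref{DG1}, we arrive at
\[
\mathcal U_{i+2}\le C^{i+1}R^C\Lambda^2(\mathcal U_i/d^2)^{\delta_0}\,\mathcal U_i .
\]
So $\mathcal U_{2i}\to0$, and $h\le2d$ on $I_n\times\R^3\times\mathsf B_1$, provided that $R^{C_1}\Lambda^{1/\delta_0}y\le\kappa d$. Here $C_1$ depends only on $s$. Since $\delta/\delta_0\le1-\delta$ and $y\lesssim\eps'$, this condition holds when $d\ge CR^{C_1}y^\delta\eps'^{\,1-\delta}$. This proves \eqref{DG}.

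Now $y\lesssim R^{2-k}(y_{n-1}+y_n)$, with $y_{-1}=0$. By the choice of $k$, Lemma \ref{weight} and \eqref{sup},
\[
\|\mathsf b\|_{\ell^{2/\delta}}\lesssim\eps+\eps^\delta\eps'^{\,1-\delta}.
\]
In particular $\eps'\lesssim\eps$, and the lemma follows.
\end{proof}

\begin{lemma}\label{close}
We have
\begin{equation}\label{W2}
\|\omega h\|_{L^2(\mathcal H_{m_1})}+\tn{\omega|D_x|^{2/3}h}\lesssim\eps,
\end{equation}
and $\mathsf Y\lesssim Y_0+\eps^2$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{MR} to $\omega h$, with $p=2$ and weight $m_1$. By \eqref{S} and Lemma \ref{weight}, all terms on its right side are $O(\eps)$, except for the one containing $Z^H$. By \eqref{GN}, we have $|\nabla_vh|^2_{m_1+9}\lesssim|h|_{\infty,m_2}|(h,\nabla_v^2h)|_{m_1}$. So that term is at most
\[
C\|Z^H\|_{L^4_{t,x}}\,\eps^{1/2}\|\omega h\|^{1/2}_{L^2(\mathcal H_{m_1})},
\]
and it can be absorbed. This proves \eqref{W2}.

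Let $z_n=\|\omega g^H\|_{L^2(I_n;\mathcal H_{25})}$. We have $g^H=h^H$ and $m_1\ge13/\eta$. Interpolation between \eqref{W2} and the last norm in $X$ gives
\[
\|z\|_{\ell^{p_2}}\lesssim\eps,\qquad\frac1{p_2}=\frac1{p_1}-\eta .
\]

We write $\mathbf N=\mathbf N(g^H)+\mathbf N(g^L)$, where only the factor $g_\pm$ in \eqref{g} is decomposed. By Lemma \ref{coef} and \eqref{GN},
\[
\|\omega\mathbf N(g^H)\|_{L^2(I_n;L^2_{22})}\lesssim\mathsf b_nz_n+\sup_{I_n}\|\nabla_xZ^L\|\,z_n+\|Z^H\|_{L^4(I_n\times\R^3)}\,\eps^{1/2}z_n^{1/2}.
\]
The choice of $\eta$ ensures that
\[
\frac\delta2+\frac1{p_2}\ge\frac1{p_0},\qquad\frac12+\frac1{2p_2}\ge\frac1{p_0}.
\]
So each of the three terms is $O(\eps^2)$ in $\ell^{p_0}$.

In $\mathbf N(g^L)$, we split also $u$ and $Z$. For the product of two low frequency factors we use $\|f^H\|\lesssim\|\nabla_xf\|$. With Bernstein's inequality,
\[
\|\mathbf N(g^L)^H\|_{22}\lesssim\big(\|u^H\|_3+\|Z^H\|+\|\nabla_xu^L\|_3+\|\nabla_xZ^L\|\big)\|\nabla_xg^L\|_{\mathcal H_{25}}.
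\]
The supremum over $I_n$ of the first factor is $O(\eps)$ in $\ell^2$, by \eqref{sup} and Lemma \ref{weight}. The second factor, multiplied by $\omega$, is $O(\eps)$ in $L^2_t$ by \eqref{W2}. So this part is $O(\eps^2)$ in $\ell^1$. Thus $\|\omega\mathbf N^H\|_{\ell^{p_0}(L^2_{22})}\lesssim\eps^2$.

Next,
\[
\|\PP\mathbf N^L\|\lesssim\|Z^L\|_{L^\infty}\|J\|+\|Z^H\|\|J\|,
\]
which is $O(\eps^2)$ in $L^1_t$. Finally, writing $g_\pm=g^\flat_\pm+h_\pm$ in $G$, we get
\[
\|G\|_{24}\lesssim(\|u\|_3+\|Z\|)\|\nabla_xg^\flat\|+\big(\|u\|_{\infty,8}+\|Z^L\|_{L^\infty}\big)\|(h,\nabla_vh)\|_{25}+\|Z^H\|\|h\|_{\infty,27}.
\]
This is $O(\eps^2)$ in $L^2_t$.
\end{proof}

Lemmas \ref{lin} and \ref{close} give $X\lesssim Y_0+(Y_0+X)^2$. For small $\eps_1$, the assumption \eqref{ap} therefore implies
\begin{equation}\label{final}
X(T)+\sup_{t\le T}\|g\|_k+\|\mathsf b\|_{\ell^{2/\delta}}\lesssim Y_0 .
\end{equation}

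\section{The proofs of our main results}

We begin with local existence and with the persistence of regularity.

\begin{lemma}\label{local}
Regular data with $\|g_0\|_{\infty,8}\le\eps_*/2$ generate a regular solution. Its time of existence is bounded below in terms of $\|g_0\|_{H^{10}_{60}}+\|Z_0\|_{H^{10}}$.
\end{lemma}
\begin{proof}
This is the usual iteration. Given $(g^n,Z^n)$, let $Z^{n+1}$ solve the two Maxwell evolution equations with current $j^n$. Let $g^{n+1}$ solve the linear equation
\[
\T g_\pm^{n+1}\pm K^n\cdot\nabla_vg_\pm^{n+1}=Q(2\mu+u^n,g_\pm^{n+1})+Q(u^n,\mu)\pm E^n\cdot v\mu .
\]
Apply \eqref{en} to $\partial^\alpha_{x,v}g^{n+1}$, $|\alpha|\le10$, with the weight $60-5|\alpha|$. The commutators with the force and the collision operator are divergences in $v$. In each product we put the factor with fewer derivatives in $L^\infty$: this is the coefficient when it carries at most six derivatives. By \eqref{GN} and the five extra powers of $\jv$ per order, the fluxes are bounded by a small multiple of the dissipation plus a multiple of the energy.

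The iterates are therefore bounded on a time interval of the stated length. So are their time derivatives in $L^\infty_8$, which keeps $\|g^n\|_{\infty,8}\le\eps_*$ for a short time. With more weights or derivatives the same estimate is linear in the top norm. Hence all norms are bounded on the same interval. By \eqref{en}, the iteration contracts in $L^2_8\times L^2$ for a short time. The limit satisfies the constraints, by the continuity equation.
\end{proof}

\begin{lemma}\label{pers}
Let a regular solution satisfy \eqref{ap} on $[0,T]$, and let $N\ge5$, $l\ge3$. Then $\sup_{t\le T}(\|g\|_{H^N_l}+\|Z\|_{H^N})$ is bounded in terms of $T,N,l$, $\|Z_0\|_{H^N}$ and $\|g_0\|_{H^N_{l'}}$, for some $l'$.
\end{lemma}
\begin{proof}
In this proof, constants may depend on the listed quantities. We write $l'$ for large weights that change from line to line.

\emph{Step 1: all weights.} Repeat the proof of Lemma \ref{weight} with any weight in place of $k$, using \eqref{en} in place of \eqref{wcoer}. The new term is absorbed on a time interval whose length is small, and $\mathcal V$ is absorbed if $\|M\|_{L^2}$ is small on that interval. A bounded number of such intervals covers $[0,T]$. With \eqref{DG}, we conclude that $\sup_t(\|g\|_{l'}+\|g\|_{\infty,l'})$ and $\tn{\nabla_vg}_{l'}$ are bounded for every $l'$.

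\emph{Step 2: velocity derivatives.} Suppose that $Z$ is bounded in $L^{2p}_{t,x}$, with $p\in\{2,3,4,20\}$. By \eqref{GN} and Step 1,
\[
\tn{K\cdot\nabla_vg}_{p,l+8}\lesssim\tn{\nabla_vg}_{2p,l'}\lesssim\tn{(g,\nabla_v^2g)}_{p,l}^{1/2}.
\]
Lemma \ref{MR}, applied to $g-g_0$, then gives for every $l$
\begin{equation}\label{Pp}
\tn{(\nabla_v^2g,\T g,|D_x|^{2/3}g)}_{p,l}+\tn{\nabla_vg}_{2p,l}\lesssim1 .
\end{equation}
The hypothesis holds for $p=2$, by \eqref{ap}. So $J$ is bounded in $L^2(H^{5/6})$ by Lemma \ref{av}. By Lemma \ref{Str}, $Z$ is bounded in $L^\infty(H^{5/6})\cap L^6_{t,x}$.

\emph{Step 3: space derivatives.} Let $p=3$ or $4$. Suppose that $Z$ is bounded in $L^\infty(H^{3/2-2/p})\cap L^{2p}_{t,x}$, so that \eqref{Pp} holds. Let $\partial_y f=f(x+y)-f(x)$ with $|y|\le1$, and put
\[
\frac1r=\frac12-\frac1p,\qquad\frac1{\tilde r}=\frac12-\frac1{2p}.
\]
Apply Lemma \ref{MR} to $\partial_y(g-g_0)$ with exponent $2$. Up to terms of size $|y|^{2/3}$, the source consists of
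\[
a[\partial_yu]:\nabla_v^2g(x+y),\qquad K\cdot\nabla_v\partial_yg,\qquad\partial_yK\cdot\nabla_vg(x+y).
\]
By H\"older's inequality, \eqref{GN} and \eqref{Pp}, their norms are bounded respectively by
\[
C\tn{\partial_yg}_{r,l'},\qquad C\tn{\partial_yg}_{r,l'}^{1/2}\|\partial_yg\|^{1/2}_{L^2(\mathcal H_l)},\qquad C\|\partial_yZ\|_{L^{\tilde r}_{t,x}} .
\]
For $p=3$ we have $r=6$ and $\tilde r=3$. Interpolating \eqref{Pp} with the $L^\infty$ bound gives $\tn{\partial_yg}_{6,l'}\lesssim|y|^{1/3}$. Sobolev embedding gives $\|\partial_yZ\|_{L^3_{t,x}}\lesssim|y|^{1/3}$. For $p=4$ we have $r=4$ and $\tilde r=\frac83$, and the two bounds are $|y|^{2/3}$ and $|y|^{5/8}$.

After absorbing the middle term, Lemma \ref{av} gives $\|\partial_yJ\|_{L^2(H^{5/6})}\lesssim|y|^{1/3}$ for $p=3$, and $\lesssim|y|^{5/8}$ for $p=4$. The case $p=3$ is available by Step 2. It bounds $J$ in $L^2(H^1)$, so the case $p=4$ is available by Lemma \ref{Str}. That case bounds $J$ in $L^2(H^{7/5})$. Lemma \ref{Str} now bounds $Z$ in $L^{40}_{t,x}\cap L^2(L^\infty)$.

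So \eqref{Pp} holds with $p=20$, and \eqref{GN} gives $\tn{\partial_y\nabla_vg}_{20,l}\lesssim|y|^{1/3}$. Since $\frac13>\frac6{20}$, Sobolev embedding in $\R^6$ bounds $\nabla_vg$ in $L^{20}(L^\infty_l)$. To summarize,
\[
\Gamma(t)=1+\|Z\|_{L^\infty}+\|\nabla_vg\|_{\infty,l'}+\|\nabla_vg\|_{l'}
\]
is bounded in $L^2(0,T)$ for every $l'$.

\emph{Step 4: higher norms.} Let $\mathcal E^2=\|g\|^2_{H^N_l}+\|Z\|^2_{H^N}$ and $\mathcal D^2=\sum_{|\alpha|\le N}\|\partial^\alpha g\|^2_{\sigma,l}$. The function $\partial^\alpha g$ solves an equation as in Lemma \ref{coef}(iv), with $\|S\|_l\lesssim\mathcal E$. The flux $G$ is a sum, over $0<\beta\le\alpha$, of terms
\[
a[\partial^\beta(2\mu+u)]\nabla_v\partial^{\alpha-\beta}g,\qquad b[\partial^\beta(2\mu+u)]\partial^{\alpha-\beta}g,\qquad\partial^\beta K\,\partial^{\alpha-\beta}g .
\]
Let $i=|\beta|$. For the quadratic terms use H\"older's inequality with exponents $2N/i$ and $2N/(N-i)$, Lemma \ref{coef}(i), and the Gagliardo-Nirenberg inequality between $L^\infty$ and $H^N$. For the terms with $\mu$, interpolate between $L^2$ and $H^N$. Since $i\ge1$, any excess weight can be placed on the low norm. This gives
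\[
\|G\|_{l+3/2}\lesssim\Gamma\mathcal E+\sum_{i=1}^N\big(\Gamma(1+\mathcal E)\big)^{i/N}\mathcal D^{1-i/N}.
\]
By \eqref{en}, Young's inequality and Maxwell's equations, $(\mathcal E^2)'\lesssim\Gamma^2(1+\mathcal E^2)$. Gronwall's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
First let the data be regular, with $Y_0$ small compared with $\eps_1$. The quantity $\eps'$ in \eqref{ap} is continuous in $T$ and is $O(Y_0)$ at $T=0$. By \eqref{final}, the assumption \eqref{ap} persists as long as the regular solution exists. By Lemmas \ref{local} and \ref{pers}, that solution is global. It satisfies \eqref{final} for all $T$.

For general data, let $\mathsf J^x_n$, $\mathsf J_n^v$ be compactly supported mollifiers. Put $Z_0^n=\mathsf J_n^xZ_0$ and
\[
g^n_0=\mathsf J^x_n\mathsf J^v_n\big(\chi(v/n)g_0\big)+\mu\int\big(1-\chi(v_*/n)\big)\mathsf J_n^xg_0\,dv_* .
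\]
These data are regular, satisfy the constraints, and have size $O(Y_0)$. No sign condition was used above, so they generate global regular solutions. By \eqref{W2}, the equation and the Aubin-Lions lemma, a subsequence of $g^n$ converges almost everywhere. It is dominated by $\jv^{-8}$, so $a[u^n]$ and $b[u^n]$ converge boundedly almost everywhere. The sequences $Z^n$ and $\nabla_vg^n$ converge weakly. Hence the limit is a solution.

The bounds in (1) follow from \eqref{final} by lower semicontinuity. The decay of $\|g(t)\|_{\infty,m}$ follows from $\mathsf b\in\ell^{2/\delta}$.

Every solution has $g$ continuous in time with values in $L^2_3$. Energy identities with weight at most $3$ are justified by mollifying in $(t,x)$, which commutes with $\T$. The function $\min(F_\pm,0)$ is bounded by $|g|$. Testing \eqref{VML} with it and using \eqref{id}, we get
\[
\frac d{dt}\|\min(F_\pm,0)\|^2\lesssim\|\min(F_\pm,0)\|^2 .
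\]
So nonnegativity is preserved. This proves (1).

Under the hypotheses of (2), Lemma \ref{pers} applies uniformly to the approximations, and the regularity follows. Call the resulting solution $(\tilde g,\tilde Z)$. Let $(g,Z)$ be any solution with the same data and $\|g\|_{\infty,8}\le\eps_*$. Then $f=g-\tilde g$ solves
\[
\T f_\pm\pm\tilde K\cdot\nabla_vf_\pm=Q(2\mu+u,f_\pm)+Q(u-\tilde u,\mu+\tilde g_\pm)\pm(E-\tilde E)\cdot v\mu\mp\nabla_v\cdot\big((K-\tilde K)g_\pm\big).
\]
On finite time intervals $\tilde E$ is bounded, and $\tilde g,\nabla_v\tilde g$ are bounded in every $L^\infty_l$. Use \eqref{en} with $m=3$, Lemma \ref{coef}(i) and Maxwell's equations. We obtain
\[
\frac d{dt}\big(\|f\|_3^2+\|Z-\tilde Z\|^2\big)\lesssim\|f\|_3^2+\|Z-\tilde Z\|^2 .
\]
Hence the two solutions coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\lambda$ be large, and let $\alpha\in(0,\frac12)$ be a small constant to be fixed below. Put
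\[
T=\frac{\lambda^{-1/2}}{\log\lambda},\qquad r=(\lambda T)^{-1/2},\qquad V(t)=\Big(2+\frac{\alpha t}T\Big)e_1,\qquad\mathsf X(t)=\int_0^tV(t')dt' .
\]
Then $r\to0$ and $T/r^2=\lambda T^2\to0$ as $\lambda\to\infty$.

\emph{Step 1: the wave.} Let $0\ne\varphi\ge0$ be smooth, radial and supported in $1\le|\xi|\le2$. Define
\begin{gather*}
\mathsf W(t,x)=\int e^{i(x\cdot\xi-t|\xi|)}\varphi(\xi)\Big(e_1-\frac{\xi_1\xi}{|\xi|^2}\Big)d\xi,\\
\mathsf A(t,x)=r^2\lambda\,\re\int_{-T}^{2T}\mathsf W\big(\lambda(t-t'),\lambda(x-\mathsf X(t'))\big)dt' .
\end{gather*}
Then $Z^0=(-\partial_t\mathsf A,\nabla_x\times\mathsf A)$ solves Maxwell's equations in vacuum. Our data are $g_0=0$ and $Z^0(0)$.

By non-stationary phase, $\mathsf W$ and its derivatives decay rapidly in $||x|-|t||$. On $[-T,2T]$ we have $|\mathsf X(t')-\mathsf X(t'')|\ge\frac32|t'-t''|$. So, again by non-stationary phase, the $L^2_x$ inner product of the integrands at $t'$ and $t''$ is $O(\lambda^{-3}\langle\lambda(t'-t'')\rangle^{-2})$. It follows that
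\begin{equation}\label{size}
\|Z^0(0)\|_{H^s}\lesssim\lambda^sr^2T^{1/2}=\lambda^{s-1}T^{-1/2}=\lambda^{s-3/4}(\log\lambda)^{1/2}.
\end{equation}
This tends to $0$ for every $s<\frac34$.

\emph{Step 2: the trap.} Write $y=\lambda(x-\mathsf X(t))$, $w=v-V(t)$ and $\mathsf A=r^2\tilde{\mathsf A}(t,y)$. Then
\[
\tilde{\mathsf A}(t,y)=\re\int_{\lambda(t-2T)}^{\lambda(t+T)}\mathsf W\Big(\tau,\ y+\tau V(t)-\frac{\alpha r^2\tau^2}2e_1\Big)d\tau .
\]
For $|y|\le1$ and $0\le t\le T$, the integrand decays rapidly in $\tau$. Hence
\[
|\partial_t\tilde{\mathsf A}|\lesssim\frac1T,\qquad\tilde{\mathsf A}=\mathsf A_*(y)+O(\alpha+r^2),\qquad\mathsf A_*(y)=\re\int_\R\mathsf W(\tau,y+2\tau e_1)d\tau .
\]
Integrating in $\tau$, and writing $\delta_{\rm D}$ for the Dirac mass, we find
\[
\mathsf U(y):=2e_1\cdot\big(\mathsf A_*(0)-\mathsf A_*(y)\big)=3\pi\int\big(1-\cos(y\cdot\xi)\big)\varphi(\xi)\,\delta_{\rm D}(2\xi_1-|\xi|)\,d\xi .
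\]
The cone $|\xi|=2\xi_1$ spans $\R^3$. So $\mathsf U(y)\ge\kappa_0|y|^2$ for $|y|\le1$, with some $\kappa_0>0$. Set
\[
\mathsf H=\frac{|w|^2}{2r^2}+\alpha y_1-V\cdot\tilde{\mathsf A}+2e_1\cdot\mathsf A_*(0)=\frac{|w|^2}{2r^2}+\mathsf U(y)+O(\alpha+r^2).
\]
Fix $\alpha$ so small that the error is at most $\kappa_0/8$ for large $\lambda$.

Let $K^0=E^0+v\times B^0$. Since $w\cdot(v\times B^0)=w\cdot(V\times B^0)$,
\[
w\cdot K^0=r^2w\cdot\big(\lambda\nabla_y(V\cdot\tilde{\mathsf A})-\partial_t\tilde{\mathsf A}\big).
\]
Also $\T y=\lambda w$ and $V'=\alpha\lambda r^2e_1$. Therefore, for $|y|,|w|\le1$,
\[
(\T+K^0\cdot\nabla_v)\mathsf H=-w\cdot\partial_t\tilde{\mathsf A}-\partial_t(V\cdot\tilde{\mathsf A})=O(1/T).
\]
Let $0\le\beta\le1$ be smooth, equal to $1$ on $(-\infty,\kappa_0/4]$ and to $0$ on $[\kappa_0/2,\infty)$. Put $\phi=\beta(\mathsf H)\mathbf 1_{|y|\le1}$. This function vanishes near $|y|=1$, so it is smooth. It is supported in $|w|\lesssim r$, and
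\[
\iint\phi\,dxdv\sim\mathsf v:=\lambda^{-3}r^3,\qquad|\nabla_v^i\phi|\lesssim r^{-i},\qquad|(\T+K^0\cdot\nabla_v)\phi|\lesssim1/T .
\]

\emph{Step 3: the contradiction.} Suppose that a solution satisfies $\|g\|_{\infty,8}\le\eps_2\le\eps_*$ on $[0,T]$. Then $\iint|E|\jv^5g^2\lesssim\|E\|\|g\|_3$. So \eqref{en}, Maxwell's equations and \eqref{size} give $\|g\|_3+\|Z\|\lesssim\lambda^{-1}T^{-1/2}$. Hence
\[
\|Z-Z^0\|\le\int_0^T\|j\|dt\lesssim\lambda^{-1}T^{1/2}.
\]
Let $\bar\mu(t)=\mu(V(t))$. Then $-\bar\mu'\gtrsim\alpha/T$, and $|F_+-\bar\mu|\lesssim\eps_2+r$ on the support of $\phi$. By \eqref{VML},
\begin{align*}
\frac d{dt}\iint(F_+-\bar\mu)\phi={}&-\bar\mu'\iint\phi+\iint(F_+-\bar\mu)(\T+K^0\cdot\nabla_v)\phi\\
&+\iint(F_+-\bar\mu)(K-K^0)\cdot\nabla_v\phi+\iint F_+\big(A:\nabla_v^2\phi+2b[2\mu+u]\cdot\nabla_v\phi\big).
\end{align*}
On the right, the second term is $O((\eps_2+r)\mathsf v/T)$. The third is
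\[
O\big(r^2\lambda^{-3/2}\|Z-Z^0\|\big)=O(\mathsf v/r^2),
\]
and the fourth is also $O(\mathsf v/r^2)$. Integrating over $[0,T]$ and dividing by $\mathsf v$, we obtain
\[
\alpha\lesssim\eps_2+r+T/r^2,
\]
with a constant independent of $\lambda$ and $\eps_2$. This is false if $\eps_2$ is small and $\lambda$ is large. Taking $\lambda=\lambda_n\to\infty$ proves the theorem.
\end{proof}

\end{document}
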